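\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\cp}{\mathbf{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\per}{\mathrm{Per}}
\newcommand{\dist}{\mathrm{dist}}

\title[Entropy of rational maps over number fields]{Entropy and periodic points of rational maps defined over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

There are two standard ways to measure the complexity of a rational map. Topological entropy counts the orbits that can be told apart, and dynamical degrees record how fast the formulas for the iterates grow. The degrees are far easier to compute, so in practice they stand in for entropy. Bedford, Diller and Kim \cite{BDK} use them this way to single out interesting pseudoautomorphisms, and they point out that the limits of the substitution are not understood. The aim of this paper is to justify it, in every dimension, for maps with algebraic coefficients that satisfy the numerical condition conjectured by Guedj to be sufficient.

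Let $X\subset\cp^N$ be a smooth irreducible complex projective variety of dimension $k\geq1$ with Fubini--Study form $\omega$. Let $f:X\dashrightarrow X$ be a dominant rational map with indeterminacy set $I$. Its \emph{dynamical degrees} are
$$
\lambda_j=\lim_{n\to\infty}\deg_j(f^n)^{1/n},\qquad \deg_j(f^n)=\int_X f^{n*}\omega^j\wedge\omega^{k-j},\qquad 0\le j\le k.
$$
Its entropy $\htop(f)$ is defined by counting separated orbits that avoid $I$. When $f$ is holomorphic, theorems of Gromov and Yomdin (see \cite{Gr,Yo}) give
$$
\htop(f)=\max_j\,\log\lambda_j. \eqno(*)
$$
Dinh and Sibony \cite{DS1} proved that the left side never exceeds the right. Equality can fail: Guedj \cite{Gu1} observed that $(z,w)\mapsto(z^2,w+1)$ has zero entropy on $\cp^2$, although $\lambda_1=\lambda_2=2$. He conjectured \cite{Gu1,Gu3} that $(*)$ holds whenever $f$ is \emph{cohomologically hyperbolic}, meaning that one degree $\lambda_p$ is strictly larger than all the others. He also conjectured that such a map has a canonical measure of maximal entropy, which is mixing and hyperbolic and describes the distribution of periodic points.

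These conclusions are known when $p=k$ \cite{Gu2,DNT}. For $p<k$ the models are H\'enon maps \cite{BS,BLS} and automorphisms \cite{Ca,DS2}. The usual way to go further is to find a model on which $f$ is algebraically stable, build invariant currents, and intersect them under an energy condition that keeps orbits away from $I$ \cite{BD,Du,DDG,DTV}. Stable models need not exist (see \cite{DR}), and the energy condition can fail \cite{Bu}. Jonsson and Reschke \cite{JR} discovered that the energy condition is automatic for birational surface maps defined over a number field. Gauthier and Vigny \cite{GV} extended this to birational maps of $\cp^k$ whose indeterminacy sets satisfy certain dimension and stability hypotheses, and obtained equidistribution of generic periodic points for such maps under a further condition. These two papers are the closest predecessors of ours.

We make no assumption about stability, invertibility or the geometry of $I$. Suppose only that $f$ is cohomologically hyperbolic and that $X$ and $f$ are defined over $\Qb$. We prove the following.
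\begin{itemize}
\item The measures $f^j_*(f^{n*}\omega^p\wedge\omega^{k-p})/\deg_p(f^n)$ converge exponentially fast, as $j$ and $n-j$ tend to infinity, to an invariant measure $\mu$. This measure charges no proper subvariety and is mixing (Theorems \ref{T:measure} and \ref{T:mixing}, Corollary \ref{C:nomass}).
\item The equality $(*)$ holds, and in fact $h_\mu(f)=\htop(f)=\log\lambda_p$. The measure $\mu$ has $p$ positive and $k-p$ negative Lyapunov exponents, with the conjectured bounds (Theorem \ref{T:entropy}, Corollary \ref{C:lyap}).
\item There are $\lambda_p^{n+o(n)}$ isolated points of period $n$, and they equidistribute to $\mu$ (Theorem \ref{T:periodic}).
\end{itemize}
We also show that $(*)$ holds for almost every complex parameter in any family over $\Qb$ whose generic member is cohomologically hyperbolic (Theorem \ref{T:family}). The parts of Guedj's conjecture that we do not reach are listed at the end of the paper.

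Our method uses no invariant currents. In \S\ref{S:degrees} we express cohomological hyperbolicity as a convexity property: on the space of orbit segments, divisors pulled back from the middle of a segment are exponentially small compared with those pulled back from its ends. This idea comes from Xie \cite{Xi}, who used it to prove that periodic points are Zariski dense. Its consequence that these points have bounded height is due to Matsuzawa and Sano \cite{MS}. In \S\ref{S:heights} we turn that bound into control of the average logarithmic distance from an orbit to $I$. In \S\ref{S:measure} we construct $\mu$ by the variational method of Szpiro, Ullmo and Zhang \cite{SUZ} and Yuan \cite{Yu}. Mixing follows by applying the same result to $f\times f$. The entropy computation in \S\ref{S:entropy} follows the plan of Bedford and Smillie \cite{BS}. De Th\'elin and Vigny \cite{DTV} adapted that plan to rational maps, assuming that the logarithmic distance to $I$ is uniformly integrable. Heights give only a bound on its integral, so we prove a version of Yomdin's theorem for which this bound suffices.

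\section{From dynamical degrees...}\label{S:degrees}

Unless we say otherwise, $f$ is cohomologically hyperbolic with largest degree $\lambda_p$, and $X\subset\cp^N$ and $f$ are defined over a number field $K\subset\C$. We may assume $\sqrt{-1}\in K$. The letter $C$ denotes constants that are independent of $n$ and $j$.

Let $U_n$ be the set of $x\in X$ such that none of $x,f(x),\dots,f^{n-1}(x)$ lies in $I$. Let $\cY_n$ be the normalized closure of
$$
\{(x,f(x),\dots,f^n(x)):x\in U_n\}
$$
in the product of $n+1$ copies of $\cp^N$ over $\mathcal O_K$. Its generic fiber $Y_n$ contains $U_n$ as an open set. Write $\pi_j$ for the projection to the $j$th factor and $H_j=\pi_j^*\mathcal O(1)$. Each $H_j$ is nef and big on $Y_n$. Since $f$ is dominant, the \emph{shifts} $(x_0,\dots,x_n)\mapsto(x_j,\dots,x_{j+m})$ define dominant morphisms $\cY_n\to\cY_m$. We set
$$
\Omega=H_0+H_n,\qquad V_n=\Omega^k=\sum_j\binom kj\deg_j(f^n)=\lambda_p^{n+o(n)},
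$$
and we define a probability measure on $U_n(\C)$ by
$$
\nu_n=V_n^{-1}(\omega+f^{n*}\omega)^k.
$$
It differs from $f^{n*}\omega^p\wedge\omega^{k-p}/\deg_p(f^n)$ by a measure of exponentially small total variation.

\begin{prop}\label{P:big}
There are positive integers $m$ and $b$ such that $H_0+H_{2m}-4H_m$ is big on $Y_{2m}$, and $bH_0-H_1$ and $bH_1-H_0$ are big on $Y_1$.
\end{prop}

\begin{proof}
The second assertion holds because $H_0$ and $H_1$ are big. For the first we use two forms of Siu's inequality for nef classes $A$ and $B$. The class $A-B$ is big if $A^k>kA^{k-1}B$ \cite[Theorem 2.2.15]{La}. If $B$ is big, then $c_k(A^jB^{k-j}/B^k)B^j-A^j$ is pseudoeffective for a constant $c_k$ depending only on $k$ \cite{Da}.

By the projection formula, $H_{2m}^jH_m^{k-j}/H_m^k=\deg_j(f^m)/\deg X$. The second inequality therefore gives
$$
H_0^{k-1-j}H_mH_{2m}^j\le c_k\deg_j(f^m)\,H_0^{k-1-j}H_m^{j+1}=c_k\deg_j(f^m)\deg_{j+1}(f^m).
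$$
Hence $(H_0+H_{2m})^{k-1}H_m\le\max_j(\lambda_j\lambda_{j+1})^{m+o(m)}$. On the other hand, $(H_0+H_{2m})^k=\lambda_p^{2m+o(m)}$. Since $\lambda_j\lambda_{j+1}<\lambda_p^2$ for all $j$, the first inequality applies when $m$ is large.
\end{proof}

Fix nonzero sections $s,s',s''$, defined over $K$, of positive multiples of these three classes. After multiplication by an integer they extend to $\cY_{2m}$ and $\cY_1$. Fix also a hypersurface $Z\subset X$, defined over $K$, that contains $X\setminus U_{2m}$, the critical set of $f$, and the zeros of $s$ in $U_{2m}$. For $0\le j\le n$ put
$$
\tau=\tau(j,n)=2^{-\min(j,n-j)/m}.
$$

\begin{lem}\label{L:max}
Suppose that $a_0,\dots,a_n,c\geq0$ satisfy
$$
4a_j\le a_{j-m}+a_{j+m}+c,\qquad a_{j\pm1}\le ba_j+c
$$
whenever the indices lie in $[0,n]$. Then $a_j\le C(\tau(a_0+a_n)+c)$, where $C$ depends only on $m$ and $b$.
\end{lem}

\begin{proof}
Let $M_i=\max\{a_j:im\le j\le n-im\}$, with $M_i=0$ if the range is empty. The first hypothesis gives $M_{i+1}\le M_i/2+c/4$. The second gives $M_0\le\max\{M_1,C(a_0+a_n+c)\}$. So $M_0\le C(a_0+a_n+c)$ and $M_i\le2^{-i}M_0+c/2$. Now take $i=\lfloor\min(j,n-j)/m\rfloor$.
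\end{proof}

\begin{cor}\label{C:small}
We have $\Omega^{k-i}H_j^i\le C\tau^iV_n$ for $0\le i\le k$, where $C$ depends only on $k,m,b$.
\end{cor}

\begin{proof}
Let $\gamma$ be a product of $k-1$ nef classes on $Y_n$. Pulling back $s,s',s''$ by the shifts shows that $a_j=H_j\cdot\gamma$ satisfies Lemma \ref{L:max} with $c=0$. Thus $H_j\cdot\gamma\le C\tau\,\Omega\cdot\gamma$, and we apply this $i$ times.
\end{proof}

The next result is Xie's \cite{Xi}. We include the proof to make clear that it uses only the existence of $s$.

\begin{prop}\label{P:periodic}
Every nonempty Zariski open set $V\subset X$ defined over $K$ contains the whole orbit of a periodic point in $X(\Qb)$.
\end{prop}

\begin{proof}
We may assume $V\cap Z=\emptyset$. After inverting finitely many primes, $X$ has a smooth model $\mathcal X$ with geometrically irreducible fibers, $V$ extends to an open set $\cV$ meeting every fiber, and $f:\cV\to\mathcal X$ is \'etale. We may also assume that $s$ vanishes at no orbit segment contained in $\cV$.

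Fix a closed fiber of $\cV$, with Frobenius map $\mathrm{Fr}$. Hrushovski's theorem (see \cite{Va}) says that an irreducible correspondence on this fiber whose projections are both dominant meets the graph of some positive power of $\mathrm{Fr}$. So $f(x)=\mathrm{Fr}^e(x)$ for some point $x$ of the fiber. As $f$ commutes with $\mathrm{Fr}$, the point $x$ is periodic, say of period $n$, and its orbit lies in $\cV$.

Let $\mathcal S$ be the scheme of tuples $(x_j)_{j\in\Z/n}$ in $\cV$ such that $f(x_j)=x_{j+1}$. It is locally cut out by $kn$ equations in a regular scheme of dimension $kn+1$, so it has dimension at least one at the orbit of $x$. Suppose that a closed fiber of $\mathcal S$ contains a curve. Let $a_j$ be the degree of $x_j^*\mathcal O(1)$ on its smooth projective model. Pulling back $s$ gives $4a_j\le a_{j-m}+a_{j+m}$ for all $j\in\Z/n$. Summing over $j$ shows that every $a_j$ vanishes, which is absurd. Hence the closed fibers of $\mathcal S$ are finite, and its generic fiber is nonempty.
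\end{proof}

\section{...to heights...}\label{S:heights}

Give $H_j$ the Fubini--Study metric at every complex place. We obtain Hermitian line bundles $\bar H_j$ and $\bar\Omega=\bar H_0+\bar H_n$ on $\cY_n$. The height of $x\in U_n(\Qb)$ with respect to $\bar H_j$ is $h(f^jx)$, where $h\ge0$ is the usual absolute height on $\cp^N$, taken with Euclidean norms at infinity. All arithmetic intersection numbers will be divided by $[K:\Q]$. A letter without a bar refers to the generic fiber.

A Hermitian line bundle is \emph{nef} if its curvature is semipositive and it has nonnegative degree on every curve in $\cY_n$, horizontal or vertical. The bundles $\bar H_j$ are nef. We need two facts from Arakelov theory.
\begin{itemize}
\item[(A1)] Products of nef bundles are nonnegative on effective cycles \cite{Zh,Mo}. So if $\bar N_1,\dots,\bar N_k$ are nef and $\sigma\neq0$ is a section of $\bar L$ over $\cY_n$, then
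$$
\bar L\cdot\bar N_1\cdots\bar N_k\ \ge\ \frac1{[K:\Q]}\sum_{\iota:K\to\C}\int_{Y_n^\iota(\C)}-\log\|\sigma\|\;c_1(\bar N_1)\wedge\dots\wedge c_1(\bar N_k).
$$
\item[(A2)] Suppose that $\bar L,\bar M$ are nef, that $\bar D=\bar L-\bar M$, and that $D$ is nef and big. Then for each $\epsilon>0$, all algebraic points $x$ outside a proper subvariety satisfy
$$
h_{\bar D}(x)\ \ge\ \frac{\bar L^{k+1}-(k+1)\bar L^k\bar M}{(k+1)D^k}-\epsilon.
$$
\end{itemize}
The second fact is Yuan's inequality \cite[Theorem 2.2]{Yu} combined with Minkowski's theorem. One passes from ample to nef bundles by adding the same small ample bundle to $\bar L$ and $\bar M$. The case $\bar M=0$ is due to Zhang \cite{Zh}.

\begin{prop}\label{P:bounded}
There is $h^*\ge1$ such that $h(x)\le h^*$ for every periodic point $x\in X(\Qb)$ whose orbit avoids $Z$.
\end{prop}

\begin{proof}
The section $s$ gives $4h(f^my)\le h(y)+h(f^{2m}y)+C$ for all $y\notin Z$. Choose $y$ in the orbit of $x$ so that $h(f^my)$ is maximal. Then $h(x)\le h(f^my)\le C/2$.
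\end{proof}

\begin{prop}\label{P:arith}
We have $\bar\Omega^{k+1}+\bar\Omega^k\bar H_j\le Ch^*V_n$, where $C$ depends only on $k,m,b$. Moreover, for any nef $\bar N_1,\dots,\bar N_k$,
\begin{equation}\label{E:arith}
\bar H_j\cdot\bar N_1\cdots\bar N_k\le C\left(\tau\,\bar\Omega\cdot\bar N_1\cdots\bar N_k+N_1\cdots N_k\right),
\end{equation}
where now $C$ depends also on $s,s',s''$.
\end{prop}

\begin{proof}
By Propositions \ref{P:periodic} and \ref{P:bounded}, the points of height at most $3h^*$ with respect to $\bar\Omega+\bar H_j$ are Zariski dense. So (A2) and Corollary \ref{C:small} give
$$
(\bar\Omega+\bar H_j)^{k+1}\le3(k+1)h^*(\Omega+H_j)^k\le Ch^*V_n.
$$
All terms in the expansion of the left side are nonnegative, and the first assertion follows.

The pullbacks of $s,s',s''$ by the shifts have supremum norms that do not depend on the shift. By (A1), the numbers $a_j=\bar H_j\cdot\bar N_1\cdots\bar N_k$ therefore satisfy Lemma \ref{L:max} with $c=C\,N_1\cdots N_k$. This proves \eqref{E:arith}.
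\end{proof}

We can now bound the average closeness of an orbit to a subvariety. Let $F$ be a tuple of homogeneous polynomials of degree $d$, not all vanishing on $X$. Write $|F|$ for the Euclidean norm of its vector of coefficients, and set
$$
u_F([v])=-\log\frac{\|F(v)\|^2}{|F|^2\,\|v\|^{2d}}.
$$
This is a continuous function from $X$ to $[0,\infty]$. When $F$ is defined over $K$, we let $h(F)$ be the height of its vector of coefficients.

\begin{cor}\label{C:depth}
If $F$ is defined over $K$, then for $0\le j\le n$,
$$
\frac1{[K:\Q]}\sum_{\iota:K\to\C}\int u_{F^\iota}\circ(f^\iota)^j\,d\nu_n^\iota\ \le\ Cdh^*+2h(F),
$$
where $C$ depends only on $k,m,b$. In particular, $\int u_F\circ f^j\,d\nu_n$ is bounded independently of $j$ and $n$.
\end{cor}

\begin{proof}
Twist $d\bar H_j$ by the fractional ideal generated by the coefficients of $F$, and divide its metric at $\iota$ by $|F^\iota|$. The resulting bundle has intersection number $d\bar H_j\bar\Omega^k+h(F)V_n$ with $\bar\Omega^k$. A component of $F$ that does not vanish on $X$ gives a section $\sigma$ of it with $-\log\|\sigma\|\ge\frac12u_{F^\iota}\circ\pi_j$. Now apply (A1) and Proposition \ref{P:arith}.
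\end{proof}

\section{...to an invariant measure...}\label{S:measure}

For a nonempty finite set $E$, let $\delta_E$ be the uniform probability measure on $E$. We call a sequence of such sets $E_i\subset X(\Qb)\setminus I$ \emph{admissible} if
\begin{itemize}
\item each $E_i$ is invariant under $\mathrm{Gal}(\Qb/K)$ and satisfies $f(E_i)=E_i$;
\item the height is bounded on $\bigcup E_i$; and
\item $\delta_{E_i}(W)\to0$ for every proper subvariety $W$ defined over $K$.
\end{itemize}
Admissible sequences exist. Indeed, list the proper subvarieties over $K$ as $W_1,W_2,\dots$, and let $E_i$ be the union of the Galois conjugates of a periodic orbit that avoids $Z\cup W_1\cup\dots\cup W_i$.

\begin{thm}\label{T:measure}
There is a probability measure $\mu=\mu_f$ on $X(\C)$ such that
\begin{equation}\label{E:rate}
\left|\int\varphi\circ f^j\,d\nu_n-\int\varphi\,d\mu\right|\le C\|\varphi\|_{C^2}\,\tau(j,n)^{1/2}
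\end{equation}
for all smooth $\varphi$. Moreover,
\begin{itemize}
\item $\delta_{E_i}\to\mu$ for every admissible sequence;
\item $\log\dist(\cdot,W)\in L^1(\mu)$ for every proper subvariety $W$ defined over $K$;
\item $\mu$ is $f$-invariant.
\end{itemize}
\end{thm}

\begin{proof}
Take an admissible sequence, and pass to a subsequence so that $\delta_{E_i}$ converges to a measure $\mu$. To prove \eqref{E:rate} we may assume that $0\le\varphi\le1$ and $-\omega\le dd^c\varphi\le\omega$.

Let $\bar B=\bar H_j$. Let $\bar A$ be the same bundle with its metric multiplied by $e^{-\varphi\circ\pi_j}$ at the place given by $K\subset\C$. Both bundles are nef. Put $\kappa=2/[K:\Q]\le1$, the weight of this place. Then
$$
\bar\Omega^k(\bar A-\bar B)=\kappa V_n\int\varphi\circ f^j\,d\nu_n.
$$
Since $\varphi\le1$, the estimate \eqref{E:arith} also holds with $\bar A$ in place of $\bar H_j$.

Let $e_r$ be the largest product of $\bar\Omega^{k+1-r}$ with $r$ factors chosen from $\bar A$ and $\bar B$. Proposition \ref{P:arith} and Corollary \ref{C:small} give $e_0\le CV_n$ and
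$$
e_{r+1}\le C(\tau e_r+\Omega^{k-r}H_j^r)\le C(\tau e_r+\tau^rV_n).
$$
So $e_r\le C\tau^{r-1}V_n$ for $r\ge1$. If we set $t=\lfloor\tau^{-1/2}\rfloor$, then $t^re_r\le CV_n$ for all $r\ge2$.

Now take $\bar L=\bar\Omega+t\bar A$ and $\bar M=t\bar B$, so that $D=\Omega$. Expanding in powers of $t$ and using $\bar\Omega^{k+1}\geq0$, we find
$$
\frac{\bar L^{k+1}-(k+1)\bar L^k\bar M}{(k+1)V_n}\ \ge\ t\kappa\int\varphi\circ f^j\,d\nu_n-C.
$$
Because $E_i$ is permuted by $f$ and by the Galois group, the average of $h_{\bar D}$ over $E_i$ is
$$
2\int h\,d\delta_{E_i}+t\kappa\int\varphi\,d\delta_{E_i}.
$$
The function $h_{\bar D}$ is nonnegative, and the proportion of $E_i$ in the exceptional subvariety of (A2) tends to zero. Letting $i\to\infty$ with $j,n$ fixed, we obtain
$$
t\kappa\int\varphi\,d\mu\ \ge\ t\kappa\int\varphi\circ f^j\,d\nu_n-C.
$$
The same inequality for $1-\varphi$ completes the proof of \eqref{E:rate}.

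It follows that $\mu=\lim f^n_*\nu_{2n}$. So $\mu$ depends on neither the admissible sequence nor the subsequence, which proves the first item. For the second, choose $F$ vanishing on $W$. Then $-\log\dist(\cdot,W)\le u_F/2+C$, and $\int u_F\,d\mu<\infty$ by Corollary \ref{C:depth} and lower semicontinuity. In particular $\mu(I)=0$, so $f$ is continuous $\mu$-almost everywhere, and invariance passes from $\delta_{E_i}$ to $\mu$.
\end{proof}

\begin{lem}\label{L:product}
If $g:X'\dashrightarrow X'$ is another cohomologically hyperbolic map over $K$, then so is $f\times g$, and $\mu_{f\times g}=\mu_f\otimes\mu_g$.
\end{lem}

\begin{proof}
The definition gives $\lambda_j(f\times g)=\max_{a}\lambda_a(f)\lambda_{j-a}(g)$, whence the first claim. Let $E_i$ and $E'_i$ be admissible for $f$ and $g$, and let $W\subset X\times X'$ be a proper subvariety over $K$. As $i'\to\infty$, the proportion of $E_i\times E'_{i'}$ lying in $W$ tends to the proportion of $x\in E_i$ such that $\{x\}\times X'\subset W$. The latter tends to zero as $i\to\infty$. There are only countably many $W$, so $E_i\times E'_{i'(i)}$ is admissible when $i'(i)$ grows quickly enough. The corresponding measures converge to $\mu_f\otimes\mu_g$.
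\end{proof}

\begin{cor}\label{C:nomass}
The measure $\mu$ charges no proper complex subvariety of $X$.
\end{cor}

\begin{proof}
Suppose $W$ is cut out on $X$ by a form of degree $d$. Choose forms $P_1,\dots,P_r$ over $K$ that give a basis for the restrictions to $X$ of all forms of degree $d$. The equation $\det(P_a(x_b))=0$ defines a proper subvariety of $X^r$ over $K$ that contains $W^r$. By Lemma \ref{L:product} and Theorem \ref{T:measure}, it has measure zero for $\mu^{\otimes r}$.
\end{proof}

Let $\Gamma_n\subset X\times X$ be the closure of the graph of $f^n$. To prove mixing, we will show that these graphs carry an admissible sequence for $f\times f$. This requires the following application of the method of Bell, Ghioca and Tucker \cite{BGT}.

\begin{lem}\label{L:graphs}
A proper subvariety $W\subset X\times X$ defined over $K$ contains only finitely many of the graphs $\Gamma_n$.
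\end{lem}

\begin{proof}
Choose a periodic point $x\in X(\Qb)$ whose orbit avoids $Z$, so that $f$ is \'etale along the orbit. Embed its field of definition in an $l$-adic field, choosing the prime $l$ so that the derivative of the return map and its inverse are both integral. For a suitable multiple $a$ of the period, $Df^a(x)\equiv\mathrm{id}\pmod{l^2}$.

Rescale local coordinates at $x$ by a high power of $l$. Then $f,\dots,f^a$ are given by convergent power series on the closed unit polydisk $\Delta$, and the series for $f^a$ is congruent to the identity modulo $l^2$. By Poonen's interpolation theorem \cite{Po}, there is a power series $\Psi$, convergent on $\Z_l\times\Delta$, with $\Psi(n,w)=f^{an}(w)$ for all $n\geq0$.

If the lemma fails, then for some $0\le c<a$ the variety $W$ contains $\Gamma_{an+c}$ for infinitely many $n$. A nonzero convergent power series has only finitely many zeros in $\Z_l$. Hence $(w,f^c\Psi(n,w))\in W$ for all $w\in\Delta$ and all $n$. As $\Delta$ is Zariski dense, $\Gamma_{an+c}\subset W$ for all $n\ge0$. So the $f^a$-orbit of a very general complex point is not Zariski dense.

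By a theorem of Amerik and Campana \cite{AC}, this implies that $f^a$ has a nonconstant invariant rational function. The product formula of Dinh and Nguy\^en \cite{DN} then gives $\lambda_j^a=\max(\lambda'_j,\lambda'_{j-1})$, where $\lambda'_0,\dots,\lambda'_{k-1}$ are the relative dynamical degrees and terms out of range are omitted. The largest $\lambda_j$ therefore occurs twice, contrary to hypothesis.
\end{proof}

\begin{thm}\label{T:mixing}
The measure $\mu$ is mixing.
\end{thm}

\begin{proof}
Let $E_i$ be admissible, and put $E_{i,n}=\{(x,f^nx):x\in E_i\}$. These sets are permuted by $f\times f$ and by the Galois group. Their heights are bounded uniformly in both $i$ and $n$, because $E_{i,n}\subset E_i\times E_i$. For fixed $n$, the measures $\delta_{E_{i,n}}$ converge to $\gamma_n=(\mathrm{id},f^n)_*\mu$, and $\delta_{E_{i,n}}(W)\to0$ for every subvariety $W$ over $K$ that does not contain $\Gamma_n$.

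List the proper subvarieties of $X\times X$ over $K$, and fix a metric for the weak topology. Choose $i(n)$ so that $\delta_{E_{i(n),n}}$ is within $1/n$ of $\gamma_n$, and so that it gives mass less than $1/n$ to each of the first $n$ subvarieties, apart from those containing $\Gamma_n$. By Lemma \ref{L:graphs}, the sequence $E_{i(n),n}$ is admissible for $f\times f$. Theorem \ref{T:measure} and Lemma \ref{L:product} now give $\gamma_n\to\mu\otimes\mu$. That is,
$$
\int\varphi\cdot(\psi\circ f^n)\,d\mu\to\int\varphi\,d\mu\int\psi\,d\mu
$$
for all continuous $\varphi,\psi$, and hence for all $\varphi,\psi\in L^2(\mu)$.
\end{proof}

\section{...to entropy}\label{S:entropy}

The first two results of this section hold for every dominant rational self-map of $X$ over $\C$. Choose a tuple $F$ of forms that defines $f$ wherever it does not vanish, and put
$$
u=u_F,\qquad S_nu=\sum_{j=0}^{n-1}u\circ f^j.
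$$
We set $S_nu=\infty$ if any of the first $n$ points of the orbit is a zero of $F$.

Embed $\cp^N$ in the Euclidean space of Hermitian matrices by $[v]\mapsto vv^*/\|v\|^2$, and use the induced distance. The image lies in the unit sphere. The matrix $F(v)F(v)^*/(|F|^2\|v\|^{2d})$ is a polynomial function $\Phi$ of $vv^*/\|v\|^2$. Writing $q=\mathrm{tr}\,\Phi$, we have on $X$
$$
f=\Phi/q,\qquad q=e^{-u}.
$$
The first formula extends $f$ smoothly to the ambient open set $\{q\neq0\}$. There is $C_0\ge1$ such that this extension satisfies $\|Df(x)\|\le C_0e^{u(x)}$ for $x\in X$.

\begin{prop}\label{P:yomdin}
Given $A\ge1$ and $\epsilon>0$, there exist $\rho>0$ and $C$ with the following property. For every $n$ and all $z_0,\dots,z_n\in X$, the set
$$
E=\{y\in X:\ S_nu(y)\le An,\ \ |f^jy-z_j|\le\rho\ \text{ for }0\le j\le n\}
$$
satisfies $\nu_n(E)\le Ce^{\epsilon n}/V_n$.
\end{prop}

\begin{proof}
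Let $Q=[0,1]^{2k}$. For a $C^r$ map $g$ on $Q$, let $\|g\|_r$ be the largest supremum norm of its derivatives of orders $1,\dots,r$. The lemma of Yomdin and Gromov \cite{Yo,Gr,Bur} states the following.
\begin{itemize}
\item[(Y)] If $\|g\|_r\le R$ with $R\ge1$, then the preimage under $g$ of any unit ball is covered by the images of at most $C_rR^{2k/r}$ maps $\psi:Q\to Q$ with $\|\psi\|_r\le1$ and $\|g\circ\psi\|_r\le1$.
\end{itemize}
We choose $r$ so that $(4kA+2k\log C_0)/r\le\epsilon/2$. We will then choose a large integer $T$, and finally $\rho\le1$. Constants written $C_r$ are independent of $T$ and $\rho$.

Call $\sigma:Q\to X$ a \emph{chart} if $\|\sigma\|_r\le\rho$. Call $\psi:Q\to Q$ a \emph{reparametrization} if it is $C^r$ and $\|D\psi\|\le1$. There are two ways to move a chart forward.

\smallskip
\emph{Single steps.} Let $\sigma$ be a chart, $L\ge0$ an integer and $z\in X$. We claim that
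$$
\{\xi\in Q:\ L\le u(\sigma\xi)<L+1,\ \ |f\sigma\xi-z|\le\rho\}
$$
is covered by at most $C_re^{4kL/r}$ reparametrizations $\psi$ such that $f\circ\sigma\circ\psi$ is a chart.

The point is to apply (Y) to the numerator and denominator before dividing. The map $G=e^L(\Phi,q)\circ\sigma$ satisfies $\|G\|_r\le C_re^L\rho$. On the set in question, $|G|\le2$ and the last coordinate of $G$ exceeds $1/e$. Apply (Y) to $10\sqrt{2k}\,G$ and a bounded number of unit balls. This covers the set by at most $C_re^{2kL/r}$ maps $\psi_1$ with
$$
\|G\circ\psi_1\|_r\le\min\{1/(10\sqrt{2k}),\ C_re^L\rho\},
$$
where the second bound comes from the chain rule. Discard any $\psi_1$ whose image misses the set. For the others, $G\circ\psi_1$ varies by at most $1/10$ on $Q$. So it has norm at most $3$ and last coordinate at least $1/4$. Dividing by that coordinate gives $\|f\circ\sigma\circ\psi_1\|_r\le C_re^L\rho$. A second application of (Y), now to $\rho^{-1}f\circ\sigma\circ\psi_1$, proves the claim.

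\smallskip
\emph{Blocks.} The set $\Lambda=\{x\in X:u(f^jx)\le AT^2\text{ for }0\le j<T\}$ is compact, and $f^T$ is smooth on an ambient neighborhood of it. Suppose that a chart $\sigma$ passes through a point $x\in\Lambda$ with $S_Tu(x)<L+1$. For small $\rho$ and $1\le i\le r$,
$$
D^i(f^T\circ\sigma)=Df^T(x)\,D^i\sigma+O(\rho^2),
$$
uniformly in $x$ and $\sigma$. So once $\rho$ is small enough in terms of $A,r,T$, we have $\|f^T\circ\sigma\|_r\le2C_0^Te^{L+1}\rho$. By (Y), for any chart $\sigma$ the set
$$
\{\xi\in Q:\ \sigma\xi\in\Lambda,\ \ S_Tu(\sigma\xi)<L+1,\ \ |f^T\sigma\xi-z|\le\rho\}
$$
is covered by at most $C_r(C_0^Te^L)^{2k/r}$ reparametrizations $\psi$ such that $f^T\circ\sigma\circ\psi$ is a chart.

\smallskip
\emph{Counting.} Divide the times $0,\dots,n-1$ into blocks of length $T$, with fewer than $T$ times left over. For $y\in E$, at most $n/T^2$ blocks contain a time $j$ with $u(f^jy)>AT^2$. Break these blocks, and the leftover times, into single steps. We obtain at most $J=\lfloor2n/T\rfloor+T$ intervals. Label each with the integer part of the sum of $u(f^jy)$ over that interval, and call the result the \emph{itinerary} of $y$. The labels add up to at most $An$, so there are at most $2^{n/T}\binom{\lfloor An\rfloor+J}{J}$ itineraries.

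Fix an itinerary. Begin with a finite cover of $X$ by charts, and apply the appropriate construction on each interval in turn. The points of $E$ with this itinerary are then covered by at most
$$
C\,C_r^J\,C_0^{2kn/r}e^{4kAn/r}\le C\,C_r^Je^{\epsilon n/2}
$$
maps $\sigma:Q\to X$ such that $\sigma$ and $f^n\circ\sigma$ both have derivative at most one. The integral of $(\omega+f^{n*}\omega)^k$ over the image of such a map is uniformly bounded. Finally, if $T$ is large enough in terms of $A,r,\epsilon$, then
$$
2^{n/T}\binom{\lfloor An\rfloor+J}{J}C_r^J\le Ce^{\epsilon n/2}
$$
for all $n$. Summing over itineraries finishes the proof.
\end{proof}

\begin{cor}\label{C:criterion}
If $\liminf_{n\to\infty}\frac1n\int S_nu\,d\nu_n<\infty$, then $(*)$ holds.
\end{cor}

\begin{proof}
For some $A$ and infinitely many $n$, the set $\{S_nu\le An\}$ has $\nu_n$-measure at least $1/2$. Remove from it the null set of points whose orbits meet $I$. By Proposition \ref{P:yomdin}, a maximal $(n+1,\rho)$-separated subset of what remains has at least $V_ne^{-\epsilon n}/(2C)$ elements. Since $V_n^{1/n}\to\max\lambda_j$, this gives one inequality in $(*)$. The other is \cite{DS1}.
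\end{proof}

We now come to the main result.

\begin{thm}\label{T:entropy}
Let $f$ be a dominant rational self-map of a smooth projective variety, both defined over $\Qb$. If $\lambda_p>\lambda_j$ for all $j\neq p$, then
$$
h_\mu(f)=\htop(f)=\log\lambda_p.
$$
\end{thm}

\begin{proof}
Since $\mu(I)=0$, we have $h_\mu(f)\le\htop(f)\le\log\lambda_p$ by \cite{Gu1,DS1}.

By Corollary \ref{C:depth}, there is $A$ such that $\nu_n\{S_nu\le An\}\ge1/2$ for all $n$. Let $\nu_n'$ be the normalized restriction of $\nu_n$ to this set, and let $\mu'_n=\frac1n\sum_{j<n}f^j_*\nu'_n$. By \eqref{E:rate}, any limit of the $\mu'_n$ is dominated by $2\mu$. Such a limit gives no mass to $I$, so it is invariant. As $\mu$ is ergodic, we conclude that $\mu'_n\to\mu$.

Given $\epsilon>0$, take $\rho$ from Proposition \ref{P:yomdin}. Choose a finite partition $\cP$ of $X$ into sets of diameter less than $\rho$ with $\mu$-null boundaries, and write $\cP^n=\bigvee_{j<n}f^{-j}\cP$. Each atom of $\cP^{n+1}$ has $\nu'_n$-measure at most $2Ce^{\epsilon n}/V_n$. Hence
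$$
H_{\nu'_n}(\cP^n)\ge\log V_n-\epsilon n-C.
$$
For fixed $a\geq1$, Misiurewicz's inequality (see the proof of \cite[Theorem 8.6]{Wa}) gives
$$
\frac1aH_{\mu'_n}(\cP^a)\ \ge\ \frac1nH_{\nu'_n}(\cP^n)-\frac{2a}n\log\#\cP.
$$
This inequality requires only that $f$ be measurable. The atoms of $\cP^a$ have $\mu$-null boundaries, because $\mu(U_a)=1$. Letting $n\to\infty$ and then $a\to\infty$, we obtain $h_\mu(f)\ge\log\lambda_p-\epsilon$.
\end{proof}

\begin{cor}\label{C:lyap}
The Lyapunov exponents $\chi_1\ge\dots\ge\chi_k$ of $\mu$ are finite. They satisfy
$$
\chi_p\ge\tfrac12\log\frac{\lambda_p}{\lambda_{p-1}}>0\qquad\text{and, if }p<k,\qquad\chi_{p+1}\le-\tfrac12\log\frac{\lambda_p}{\lambda_{p+1}}<0.
$$
\end{cor}

\begin{proof}
De Th\'elin \cite{DT} proved this for any ergodic measure of entropy $\log\lambda_p$ that integrates the logarithm of the distance to the union of $I$ and the critical set. Theorems \ref{T:measure}, \ref{T:mixing} and \ref{T:entropy} supply these hypotheses.
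\end{proof}

\section{The distribution of periodic points}

Let $\per_n$ be the set of isolated points of $\{x\in U_n:f^nx=x\}$, counted without multiplicity. It is a finite subset of $X(\Qb)$, permuted by $f$ and by the Galois group. So far we have equidistribution only for periodic points that escape from every subvariety. We now show that almost all of $\per_n$ does so. For other recent work on counting periodic points, see Li \cite{Li}.

\begin{thm}\label{T:periodic}
Under the hypotheses of Theorem \ref{T:entropy},
\begin{itemize}
\item $\#\per_n=\lambda_p^{n+o(n)}$;
\item the same estimate holds for the number of hyperbolic points in $\per_n$ with exactly $p$ expanding multipliers; and
\item $\delta_{\per_n}\to\mu$ as $n\to\infty$.
\end{itemize}
\end{thm}

\begin{proof}
We start with upper bounds. The locus $\{\pi_0=\pi_n\}\subset Y_n$ is cut out by $2\times2$ minors, which are sections of the globally generated bundle $\Omega$. By B\'ezout's inequality, its intersection with a subvariety $D$ of pure dimension $e$ has at most $\Omega^e\cdot D$ isolated points. Taking $D=Y_n$ gives $\#\per_n\le V_n$.

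Next let $W\subset X$ be cut out by a form of degree $d$. Take $D=\pi_j^{-1}(W)$ with $j=\lfloor n/2\rfloor$. Since $f^j$ permutes $\per_n$, Corollary \ref{C:small} gives
\begin{equation}\label{E:few}
\#(\per_n\cap W)\le d\,\Omega^{k-1}H_j\le Cd\,2^{-n/2m}V_n.
\end{equation}

For the lower bound we use Katok's closing lemma, as extended to meromorphic maps by De Th\'elin and Nguyen Van Sang \cite{DTN}. (When $p=k$, the lower bound is also contained in \cite{DNT}.) The lemma applies to ergodic hyperbolic measures with the integrability used in Corollary \ref{C:lyap}. Let $(\hat f,\hat\mu)$ be the natural extension. For each $\rho>0$, a small piece $B$ of a Pesin set has $\hat\mu(B)>0$ and the following property. If $\hat x\in B\cap\hat f^{-n}B$, then there is a hyperbolic point $z\in\per_n$, with $p$ expanding multipliers, such that $|f^jz-f^jx_0|<\rho$ for $0\le j\le n$.

Mixing passes to the natural extension. So the set $B_n$ of points $x_0$ that arise in this way has $\mu$-measure bounded away from zero for all large $n$. Now fix $\epsilon>0$ and apply the Brin--Katok theorem \cite{BK} to the shift on the compact space of sequences in $X$. If $\rho$ is small enough in terms of $\epsilon$, it shows that for almost every $x$, the Bowen ball of length $n$ and radius $2\rho$ about $x$ eventually has measure at most $\lambda_p^{-n}e^{\epsilon n}$. Hence for large $n$ the set $B_n$ contains at least $\lambda_p^ne^{-2\epsilon n}$ points that are $(n,2\rho)$-separated. The periodic points shadowing them are distinct. This proves the first two items.

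Finally, let $E_n\subset\per_n$ consist of the points whose orbits avoid $Z$. By \eqref{E:few}, the complement of $E_n$ has at most $Cn2^{-n/2m}V_n$ elements, which is $o(\#\per_n)$ by the first item. For the same reason $\delta_{E_n}(W)\to0$ for every proper subvariety $W$. Together with Proposition \ref{P:bounded}, this shows that $E_n$ is admissible. The third item now follows from Theorem \ref{T:measure}.
\end{proof}

\section{Maps with transcendental coefficients}

The constants in Corollary \ref{C:depth} are uniform enough to give information about complex parameters. Let $S$ be an irreducible variety over $\Qb$. Let $f_t:X_t\dashrightarrow X_t$, $t\in S$, be an algebraic family over $\Qb$ of dominant rational self-maps of smooth irreducible varieties $X_t\subset\cp^N$. Every complex rational map is a generic member of some such family. The degrees of the iterates of $f_t$ take their generic values whenever $t$ lies in no proper subvariety defined over $\Qb$, and so for almost every $t$.

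\begin{thm}\label{T:family}
If the generic member of the family is cohomologically hyperbolic, then $f_t$ satisfies $(*)$ for Lebesgue almost every $t\in S(\C)$.
\end{thm}

\begin{proof}
We are free to shrink $S$, and we work over a number field $K$. We may assume that $S$ is a finite \'etale cover of an affine open subset of $\mathbf A^e$, and that $f_t$ is given by a tuple $F_t$ whose coefficients are regular on $S$.

Apply Proposition \ref{P:big} to the generic member. After twisting by an ample bundle on a compactification of $S$, the sections $s,s',s''$ extend to the normalized spaces of orbit segments of the whole family. Shrinking $S$ again, we may assume that they specialize to nonzero sections for every $t$. Only the existence of these sections was used to prove Corollary \ref{C:depth}. So the corollary applies to $f_t$ for all $t\in S(\Qb)$, with the same $m$ and $b$.

The extension of $s$ gives
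$$
4h(f_t^my)\le h(y)+h(f_t^{2m}y)+C(1+h(t))
$$
away from its zeros. We may therefore take $h^*=C(1+h(t))$ in Proposition \ref{P:bounded}. We also have $h(F_t)\le C(1+h(t))$. Put
$$
R_n(t)=\frac1n\int S_nu_{F_t}\,d\nu_{n,t}\ \ge0.
$$
By Corollary \ref{C:depth}, the average of $R_n$ over the $\mathrm{Gal}(\Qb/K)$-orbit of any $t\in S(\Qb)$ is at most $C(1+h(t))$.

Fix an elliptic curve over $\Q$. Let $T_i\subset S$ consist of the points lying over $e$-tuples of $x$-coordinates of its $i$-torsion points. These sets are Galois invariant and have uniformly bounded height. Since torsion points equidistribute to Haar measure, the measures $\delta_{T_i}$ converge to a probability measure $\eta$ on $S(\C)$ with the same null sets as Lebesgue measure.

For fixed $n$, the degree $V_n$ is constant on a Zariski open subset of $S$. On that subset $R_n$ is lower semicontinuous, by Fatou's lemma. Hence
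$$
\int R_n\,d\eta\le\liminf_{i\to\infty}\int R_n\,d\delta_{T_i}\le C.
$$
Using Fatou's lemma once more, we find that $\liminf_nR_n(t)<\infty$ for almost every $t$. Corollary \ref{C:criterion} applies to each such $t$.
\end{proof}

{\bf Concluding remarks.}
Three parts of Guedj's conjecture are not settled here. First, we do not know whether the exceptional set in Theorem \ref{T:family} contains any cohomologically hyperbolic maps. Buff's examples \cite{Bu}, built from Liouville parameters, suggest that the integral in Corollary \ref{C:criterion} need not always be bounded. Second, we have not shown that $\mu$ is the only measure of maximal entropy. Third, we count hyperbolic periodic points only up to a subexponential factor, so we cannot say that they make up most of $\per_n$.

A birational map of a threefold is cohomologically hyperbolic exactly when $\lambda_1(f)\neq\lambda_1(f^{-1})$. Our theorems therefore apply to all such maps over $\Qb$, including pseudoautomorphisms and polynomial automorphisms of $\C^3$. The three dimensional Coxeter maps of \cite{BDK} have $\lambda_1=\lambda_2$ and lie outside this class. Perroni and Zhang \cite{PZ} verified $(*)$ for the Coxeter maps by restricting to an invariant surface. It would be interesting to know whether a map with repeated largest degree can violate $(*)$ without preserving a fibration.

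\end{document}
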